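\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{subsection}

\title{On quadratic points of quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

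\begin{document}

\begin{abstract}
Let $X$ be a quartic del Pezzo surface over a number field, with points over every completion. Colliot-Th\'el\`ene's conjecture on rationally connected varieties, applied to the Hilbert square of $X$, predicts that $X$ has a point over a quadratic extension. This was known to follow from Schinzel's hypothesis. We prove it unconditionally, and show that the completions of the quadratic extension can be prescribed at finitely many places. We then prove the conjecture in full for these Hilbert squares: their rational points are dense in the Brauer--Manin set. The first quadratic point is obtained from a secant line of a universal torsor.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A quartic del Pezzo surface $X$ over a number field $k$ is a smooth intersection of two quadrics in $\PP^4_k$. By an example of B. Birch and P. Swinnerton-Dyer \cite{BSD75}, such a surface can be \emph{locally soluble}, meaning that $X(k_v) \neq \emptyset$ for all places $v$, and still have no rational point. Codimension $2$ linear sections always give points of degree at most $4$. By the theorems of Amer, Brumer and Springer, a point of odd degree forces a rational point. So the remaining issue in finding the least degree of a point on a surface with $X(k) = \emptyset$ is whether $X$ has a \emph{quadratic point}, that is, a point over an extension of degree at most $2$.

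This problem was taken up by B. Creutz and B. Viray. They proved in \cite{CV23} that $X$ always has a zero-cycle of degree $2$ and has quadratic points over all completions. Under Schinzel's hypothesis and a condition on $X$, they also obtained quadratic points over $k$. In \cite{CV25} they constructed quartic del Pezzo surfaces over $\Q$ with no quadratic point; see \cite{NSSZ26} for examples over $\mathbb{F}_p(t)$. The difficulty is special to surfaces, since J.-L. Colliot-Th\'el\`ene \cite{CT24} has shown that smooth intersections of two quadrics in $\PP^n_k$ have quadratic points for $n \geq 5$.

The surface $X$ has a quadratic point exactly when the rationally connected fourfold
\[ Z = \Hilb^2(X) \]
has a rational point. A conjecture of Colliot-Th\'el\`ene \cite{CT03} asserts that $Z(k)$ is dense in the Brauer--Manin set $Z(\A_k)^{\Br}$. If $X$ is locally soluble, then this set is nonempty, as one sees by doubling an adelic point of $X$. So every locally soluble $X$ is expected to have a quadratic point.

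The known approach, used in \cite{CV23}, sends a length $2$ subscheme to the quadric through $X$ that contains its span. This makes $Z$ birational to a fibration in Severi--Brauer threefolds over $\PP^1$, and Schinzel's hypothesis implies the conjecture for such fibrations \cite{CTSD94}. However, the degenerate fibres lie over the roots of the discriminant of the pencil, which is in general an irreducible quintic. This is outside the range of the unconditional fibration theorems of \cite{HW16} and \cite{HWW22}. (For pencils with rational singular members, see also \cite{Lines26}.)

In this paper we settle the locally soluble case unconditionally. Our first theorem produces the quadratic points.

\begin{thm} \label{thm:existence}
Let $X$ be a locally soluble quartic del Pezzo surface over a number field $k$. Then $X$ has a quadratic point. More precisely, let $\Sigma$ be a finite set of places of $k$, and let $K_v$ be a quadratic \'etale $k_v$-algebra for each $v \in \Sigma$. Then there is a quadratic field extension $K/k$ such that
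\[ X(K) \neq \emptyset \quad \text{and} \quad K \otimes_k k_v \cong K_v \;\; \text{for all } v \in \Sigma. \]
\end{thm}

Our second theorem is Colliot-Th\'el\`ene's conjecture for $Z$.

\begin{thm} \label{thm:density}
Let $X$ be as in Theorem \ref{thm:existence}, and let $Z = \Hilb^2(X)$.
\begin{enumerate}[(1)]
\item The set $Z(k)$ is nonempty and dense in $Z(\A_k)^{\Br}$.
\item If the discriminant quintic of the pencil of quadrics through $X$ is irreducible, then $Z$ satisfies weak approximation.
\end{enumerate}
\end{thm}

Quartic del Pezzo surfaces are the only minimal geometrically rational surfaces for which the bound in part (2) of the next statement is not classical.

\begin{cor} \label{cor:degrees}
Let $k$ be a number field.
\begin{enumerate}[(1)]
\item Every locally soluble quartic del Pezzo surface over $k$ lies, in suitable coordinates on $\PP^4_k$, on the quadric $x_0x_1 + x_2x_3 + x_4^2 = 0$.
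\item Every locally soluble smooth projective geometrically rational surface over $k$ has a closed point of degree at most $3$.
\end{enumerate}
\end{cor}

The geometric input comes from recent work of Y. Tschinkel and Z. Zhang \cite{TZ26}. They proved that a universal torsor over a quartic del Pezzo surface is rational \emph{provided that it has a rational point}. Their key lemma says that the projectivised torsor in $\PP^{15}$ has exactly one secant line through a general point. We apply this lemma to torsors that need not have any rational point, where it gives the following.

\begin{thm} \label{thm:torsor}
Let $X$ be a quartic del Pezzo surface over a field of characteristic $0$. If there exists a universal torsor over $X$, then $X$ has a quadratic point.
\end{thm}

Local solubility does not formally give a universal torsor, since the obstruction may be a nonzero class that vanishes at every place. We show that this can happen only if one of the five singular quadrics through $X$ is defined over $k$, and in that case quadratic points are easy to find. To pass from one quadratic point to a dense set of them, we alternate between two kinds of approximation. The first fixes the quadratic field and moves the point, using a theorem of P. Salberger and A. Skorobogatov \cite{SS91}. The second fixes a quadric of the pencil and moves the quadratic field.

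\begin{rmk}
Some hypothesis on $X$ is needed in Theorem \ref{thm:existence}, by \cite{CV25}. We do not prove Colliot-Th\'el\`ene's conjecture for $\Hilb^2(X)$ when $X$ fails to be locally soluble, nor do we prove it for $X$ itself. On the other hand, our theorems allow $X$ to have a Brauer--Manin obstruction to rational points.
\end{rmk}

\subsection{Plan of the paper}

In \S\ref{section:secants} we recall the secant property of universal torsors and deduce Theorem \ref{thm:torsor}. In \S\ref{section:first} we construct a point of $X$ over a quadratic field that splits at a given finite set of places. This rests on a computation with the Picard lattice, which is carried out in \S\ref{subsection:lattice}. In \S\ref{section:approximation} we perform the approximation steps and prove Theorems \ref{thm:existence} and \ref{thm:density} and Corollary \ref{cor:degrees}.

\subsection{Notation and conventions} \label{subsection:notation}

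The field $k$ has characteristic $0$, and is a number field from \S\ref{section:first} onwards. A bar over a variety denotes base change to an algebraic closure $\bar{k}$. For a finite abelian group $A$ we put $A^\vee = \mathrm{Hom}(A, \Q/\Z)$.

We use the following classical facts about a quartic del Pezzo surface $X$; see \cite[Chapter IV]{Man86} and \cite[Chapitre 3]{Wit07}. The surface $\bar{X}$ is the blowup of $\PP^2$ at five points. It contains $16$ lines, each meeting five others. If two lines meet, their sum is one of ten \emph{conic classes} $\gamma$. The linear system $|\gamma|$ is a base point free pencil with exactly four singular members, each a pair of lines. The pencil $(Q_t)_{t \in \PP^1}$ of quadrics through $X$ has five singular members, each a cone over a smooth quadric surface with vertex off $X$. These correspond Galois-equivariantly to the five pairs $\{\gamma, -K_X - \gamma\}$.

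We write $\Lambda = \Pic \bar{X}$. The orthogonal complement of $K_X$ in $\Lambda$ is the root lattice
\[ D_5 = \{x \in \Z^5 \mid x_1 + \cdots + x_5 \in 2\Z\}, \]
and orthogonal projection maps $\Lambda$ onto $D_5^* = \Z^5 \cup (\frac{1}{2} + \Z)^5$. The five pairs of conic classes project to the pairs $\pm e_i$, where $e_1, \ldots, e_5$ is the standard basis. We let $L$ be the splitting field of $\Lambda$ and put $G = \Gal(L/k)$. Then $G$ is a subgroup of the Weyl group $W(D_5)$ of signed permutations with an even number of sign changes.

Let $T$ be the $k$-torus with character lattice $\Lambda$. By \cite[\S 2.0--2.2]{CTS87}, there is a class $e(X) \in H^2(k, T)$, compatible with field extensions, which vanishes if and only if a universal torsor $\cT \to X$ exists. It vanishes if $X(k) \neq \emptyset$. Twisting a universal torsor by $\tau \in H^1(k, T)$ gives another one, and subtracts $\tau$ from the class of each fibre.

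Over a local field, we use without comment that a smooth irreducible variety with a rational point has Zariski dense rational points in every neighbourhood of that point. We also use that the isomorphism class of the fibre of a finite \'etale morphism, and the value of a Brauer class, are locally constant.

\section{Secants of universal torsors} \label{section:secants}

This section contains the geometry. Proposition \ref{prop:secant} is due to Tschinkel and Zhang \cite[Lemmas 3.1 and 3.2]{TZ26}. We include a proof, which follows their argument and uses their test points, but reads off the required ranks from the configuration of lines in place of a machine computation.

\subsection{The Cox cone} \label{subsection:cone}

Let $\cT \to X$ be a universal torsor. The ring of regular functions on $\bar{\cT}$ is the Cox ring $\bigoplus_{D \in \Lambda} H^0(\bar{X}, \mathcal{O}(D))$. By \cite[Theorem 3.2]{BP04}, it is generated by the equations $x_\ell$ of the $16$ lines. The span of the $x_\ell$ is Galois stable, so it descends to the dual of a $16$-dimensional $k$-vector space $V$. We obtain a $k$-morphism $\cT \to V$. It identifies $\bar{\cT}$ with a dense open subset of the spectrum $U \subseteq \bar{V}$ of the Cox ring, which is an irreducible cone of dimension $8$ (see \cite{BP04} or \cite[\S 3]{TZ26}).

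\begin{prop} \label{prop:secant}
There is a dense open subset $V^\circ \subseteq V$ over which the addition map
\[ \sigma \colon \cT \times \cT \longrightarrow V \]
is finite \'etale of degree $2$. The two points of each geometric fibre over $V^\circ$ are exchanged by swapping the factors.
\end{prop}

We first describe the quadrics containing $U$ that we need. Let $\gamma$ be a conic class with singular members $\ell_j + \ell_j'$, $1 \leq j \leq 4$. Any two of the four products $x_{\ell_j}x_{\ell_j'}$ form a basis of $H^0(\bar{X}, \mathcal{O}(\gamma))$. The linear relations among these products are quadratic forms vanishing on $U$. Let $\mathcal{R}$ be the span of these forms as $\gamma$ varies, write $R(x, v) = R(x + v) - R(x) - R(v)$ for $R \in \mathcal{R}$, and set
\[ N(x) = \{v \in \bar{V} \mid R(x, v) = 0 \text{ for all } R \in \mathcal{R}\}. \]
If $v \in N(x)$, then for each $\gamma$ the four numbers
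\begin{equation} \label{eq:polar}
x_{\ell_j}v_{\ell_j'} + x_{\ell_j'}v_{\ell_j}, \qquad 1 \leq j \leq 4,
\end{equation}
are the values of one linear form on $H^0(\bar{X}, \mathcal{O}(\gamma))$ at the four products. Hence \emph{if two of the numbers \eqref{eq:polar} vanish, then all four do}.

\begin{proof}[Proof of Proposition \ref{prop:secant}]
By Lemma \ref{lem:quadrilateral} below, the addition map $U \times U \to \bar{V}$ is \'etale at some point, hence dominant, and $\dim N(x) \leq 1$ for general $x$. Take a general $x \in \bar{V}$. It has a decomposition $x = u + u'$ with $u, u' \in U$, and $R(x) \neq 0$ for some $R \in \mathcal{R}$. In particular $u \neq u'$.

For every such decomposition and every $R' \in \mathcal{R}$, we have
\[ R'(x, u - u') = 2R'(u) - 2R'(u') = 0. \]
So $N(x)$ is a line, say spanned by $w$, and $u - u' = sw$ for some scalar $s$. The equation
\[ 0 = R(2u) = R(x + sw) = R(x) + s^2R(w) \]
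determines $s$ up to sign. Thus the general fibre of $U \times U \to \bar{V}$ consists of the two points $(u, u')$ and $(u', u)$. Since $\bar{\cT}$ is open and dense in $U$ and the characteristic is $0$, the proposition follows.
\end{proof}

\begin{lem} \label{lem:quadrilateral}
There are smooth points $p, q \in U$ such that $T_pU \oplus T_qU = \bar{V}$ and $\dim N(p + q) \leq 1$.
\end{lem}
\begin{proof}
Regard $\bar{X}$ as a blowup of $\PP^2$. Let $a$ and $b$ be the exceptional curves over two of the points, let $c$ be the proper transform of the line joining them, and let $d$ be the proper transform of the conic through all five points. Then
\[ a \cdot b = c \cdot d = 0, \qquad a \cdot c = a \cdot d = b \cdot c = b \cdot d = 1, \qquad a + b + c + d = -K_X. \]
So each of the other twelve lines meets exactly one of $a, b, c, d$, and each of $a, b, c, d$ meets three of the twelve. Let $p \in \bar{V}$ have coordinates $p_a = p_b = 1$ and all others $0$. Define $q$ in the same way using $c$ and $d$.

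We have $p \in U$. Indeed, a $\Lambda$-homogeneous polynomial that does not vanish at $p$ involves a monomial $x_a^ix_b^j$. The divisor $ia + jb$ is the only effective divisor in its class, so the polynomial is a multiple of this monomial, and is therefore nonzero in the Cox ring.

Let $v \in T_pU \subseteq N(p)$, and let $m \neq a$ be a line meeting $a$. At most two singular members of $|a + m|$ contain $a$ or $b$. So two of the numbers \eqref{eq:polar} vanish for $x = p$, and hence all do. The number attached to the member $a + m$ is $v_m$, so $v_m = 0$. The same holds for lines meeting $b$. Thus $T_pU$ lies in the coordinate subspace indexed by $a$, $b$ and the six other lines meeting $c$ or $d$. This subspace has dimension $8 = \dim U$, so it equals $T_pU$ and $p$ is a smooth point. By symmetry, $q$ is a smooth point of $U$, and $T_qU$ is the coordinate subspace indexed by $c$, $d$ and the six other lines meeting $a$ or $b$. The two subspaces are complementary.

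Now let $v \in N(p + q)$, and let $m$ be one of the twelve other lines. By symmetry we may assume that $m$ meets $a$. Since $(a + m) \cdot c = (a + m) \cdot d = 1$, neither $c$ nor $d$ lies in a member of $|a + m|$. So $v_m = 0$ as before. Next, $(a + c) \cdot b = (a + c) \cdot d = 1$, so three of the numbers \eqref{eq:polar} vanish for the class $a + c$. The fourth gives $v_a + v_c = 0$. Likewise $v_a + v_d = v_b + v_c = 0$. Hence $v$ is a multiple of $p - q$.
\end{proof}

\subsection{Quadratic points from secants} \label{subsection:points}

For a field $F \supseteq k$ and $s \in V^\circ(F)$, write $\sigma^{-1}(s) = \Spec K_s$. Then $K_s$ is a quadratic \'etale $F$-algebra, and the first projection gives a point of $\cT(K_s)$, hence of $X(K_s)$.

\begin{proof}[Proof of Theorem \ref{thm:torsor}]
Since $V$ is a vector space over an infinite field, there is a point $s \in V^\circ(k)$. Then $X(K_s) \neq \emptyset$.
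\end{proof}

Over a number field we can also control $K_s$.

\begin{lem} \label{lem:secantfields}
Let $k$ be a number field, let $\Sigma$ be a finite set of places, and suppose that $\cT(k_v) \neq \emptyset$ for all $v \in \Sigma$. Given quadratic \'etale $k_v$-algebras $K_v$ for $v \in \Sigma$, there exists $s \in V^\circ(k)$ with $K_s \otimes_k k_v \cong K_v$ for all $v \in \Sigma$.
\end{lem}
\begin{proof}
Fix $v \in \Sigma$. The Weil restriction $R_{K_v/k_v}\cT_{K_v}$ is smooth and geometrically integral, and has a $k_v$-point, so its $k_v$-points are Zariski dense. Its trace map to $V_{k_v}$ is geometrically isomorphic to $\sigma$, hence dominant. So there is a point $P \in \cT(K_v)$, with conjugate $P'$, such that $s_v = P + P'$ lies in $V^\circ(k_v)$. The morphism
\[ (P, P') \colon \Spec K_v \longrightarrow \sigma^{-1}(s_v) \]
is bijective on geometric points by Proposition \ref{prop:secant}, so $K_{s_v} \cong K_v$. Now choose $s \in V^\circ(k)$ close to $s_v$ for every $v \in \Sigma$.
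\end{proof}

\section{The first quadratic point} \label{section:first}

From now on $k$ is a number field and $X$ is locally soluble. In this section we prove the case of Theorem \ref{thm:existence} in which all the algebras $K_v$ are split. The argument is given in \S\ref{subsection:split}, and the two lemmas behind it in \S\ref{subsection:torsors} and \S\ref{subsection:lattice}.

\subsection{Fields split at given places} \label{subsection:split}

\begin{prop} \label{prop:split}
For every finite set $\Sigma$ of places of $k$, there is a quadratic field extension $K_0/k$ such that $X(K_0) \neq \emptyset$, every $v \in \Sigma$ splits in $K_0$, and $K_0 \not\subseteq L$.
\end{prop}
\begin{proof}
It suffices to find a quadratic \'etale algebra $K_0$ with $X(K_0) \neq \emptyset$ that is split at $\Sigma$ and nonsplit at some place $w \notin \Sigma$ that splits completely in $L$. We distinguish two cases.

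\vspace{1ex}
\noindent {\it Case 1: no singular quadric through $X$ is defined over $k$.} Fix any place $w \notin \Sigma$ with $k_w \neq \mathbb{C}$ that splits completely in $L$. By Lemma \ref{lem:torsors} below, there is a universal torsor over $X$ with points at all places of $\Sigma \cup \{w\}$. Apply Lemma \ref{lem:secantfields} with $K_v = k_v \times k_v$ for $v \in \Sigma$ and with $K_w$ a field.

\vspace{1ex}
\noindent {\it Case 2: some singular quadric through $X$ is defined over $k$.} Here the construction is standard. Projection from the vertex is a finite morphism $X \to Y$ of degree $2$ onto a smooth quadric surface, branched along a smooth curve. The quadric $Y$ is locally soluble because $X$ is. So it has a rational point by the Hasse--Minkowski theorem, and satisfies weak approximation.

For $v \in \Sigma$, let $y_v \in Y(k_v)$ be the image of a point of $X(k_v)$ off the ramification curve. The fibre over $y_v$ is split. Choose a finite place $w \notin \Sigma$ that splits completely in a finite extension of $L$ over which the branch curve has a point. Near a $k_w$-point of the branch curve, the cover has equation $u^2 = g$ with $g$ a local coordinate. So there is a point $y_w \in Y(k_w)$ at which $g$ is not a square. The fibre over any $y \in Y(k)$ close to $y_w$ and to all the $y_v$ is the spectrum of a suitable algebra $K_0$.
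\end{proof}

\subsection{Existence of torsors} \label{subsection:torsors}

\begin{lem} \label{lem:torsors}
Assume that no singular quadric through $X$ is defined over $k$. Then for every finite set $\Sigma$ of places, there is a universal torsor $\cT \to X$ with $\cT(k_v) \neq \emptyset$ for all $v \in \Sigma$.
\end{lem}
\begin{proof}
We use Poitou--Tate duality for tori \cite[I.2.3, I.2.13 and I.4.20]{Mil06}. It gives isomorphisms $H^1(k_v, T) \cong H^1(k_v, \Lambda)^\vee$ and an exact sequence
\begin{equation} \label{eq:poitoutate}
H^1(k, T) \longrightarrow \bigoplus_v H^1(k_v, T) \overset{\theta}\longrightarrow H^1(k, \Lambda)^\vee \longrightarrow H^2(k, T) \longrightarrow \prod_v H^2(k_v, T),
\end{equation}
where $\theta$ is dual to restriction.

Since $\Lambda$ is torsion free, we have $H^1(k, \Lambda) = H^1(G, \Lambda)$ and $H^1(k_v, \Lambda) = H^1(G_v, \Lambda)$, where $G_v \subseteq G$ is a decomposition group. By Chebotarev's theorem, every cyclic subgroup of $G$ is a decomposition group at some $v \notin \Sigma$. By assumption, $G$ preserves none of the pairs $\{\pm e_i\}$. So Lemma \ref{lem:lattice} (3) shows that
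\[ H^1(k, \Lambda) \longrightarrow \prod_{v \notin \Sigma} H^1(k_v, \Lambda) \]
is injective. Dually, the restriction of $\theta$ to $\bigoplus_{v \notin \Sigma} H^1(k_v, T)$ is surjective.

This has two consequences. First, the last map in \eqref{eq:poitoutate} is injective. The class $e(X)$ vanishes at every place by local solubility, so $e(X) = 0$ and a universal torsor exists. Second, $H^1(k, T) \to \bigoplus_{v \in \Sigma} H^1(k_v, T)$ is surjective, because any element of the target can be completed outside $\Sigma$ to an element of $\ker \theta$. Choose $x_v \in X(k_v)$ for $v \in \Sigma$. We can then twist the torsor so that its fibre over each $x_v$ is trivial.
\end{proof}

\subsection{Cohomology of the Picard lattice} \label{subsection:lattice}

Parts (1) and (2) of the next lemma are well known (see \cite[Chapitre 3]{Wit07}). They come out of the same calculation as part (3).

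\begin{lem} \label{lem:lattice}
Let $G$ be any subgroup of $W(D_5)$, and consider its action on the set $\{1, \ldots, 5\}$ indexing the pairs $\{\pm e_i\}$.
\begin{enumerate}[(1)]
\item The group $H^1(G, \Lambda)$ is killed by $2$.
\item If the action is transitive, then $H^1(G, \Lambda) = 0$.
\item If the action has no fixed point, then every nonzero class in $H^1(G, \Lambda)$ has nonzero restriction to some cyclic subgroup.
\end{enumerate}
\end{lem}
\begin{proof}
The group $H^1(G, \Lambda)$ is the cokernel of $\Lambda_\Q^G \to (\Lambda_\Q/\Lambda)^G$. Since $\Lambda_\Q = \Q K_X \oplus \Q^5$, this gives
\begin{equation} \label{eq:h1}
H^1(G, \Lambda) = \frac{\{y \in \Q^5 \mid gy - y \in D_5 \text{ for all } g \in G\}}{D_5^* + (\Q^5)^G},
\end{equation}
compatibly with restriction to subgroups. Let $y$ represent a class. Note that $y$ is $G$-invariant modulo $\Z^5$.

Call an orbit $O \subseteq \{1, \ldots, 5\}$ \emph{reversed} if $ge_i = -e_i$ for some $g \in G$ and some (equivalently, every) $i \in O$. On a reversed orbit, the coordinates $y_i$ are all congruent to $0$ or all congruent to $\frac{1}{2}$ modulo $\Z$. We call this residue the value of $y$ on $O$. If $O$ is not reversed, then $G$ permutes the vectors $\varepsilon_ie_i$, $i \in O$, for suitable signs $\varepsilon_i$, and $\varepsilon_iy_i$ is independent of $i \in O$ modulo $\Z$. By adding a rational multiple of the invariant vector $\sum_{i \in O}\varepsilon_ie_i$, we can give $y$ either of the values $0$ and $\frac{1}{2}$ on $O$ without changing its class.

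In particular, we can arrange that $2y \in \Z^5$, which proves (1). If $y$ has the same value on all reversed orbits, then we can arrange that $y \in D_5^*$, so its class is zero. Thus a nonzero class requires two reversed orbits with different values. This proves (2).

For (3), let $y$ represent a nonzero class. As there is no fixed point, the two orbits just found are, after renumbering, $\{1, 2\}$ and $\{3, 4, 5\}$. Modulo $D_5^*$ we may take $y = \frac{1}{2}(e_1 + e_2)$. The condition $gy - y \in D_5$ says that each $g \in G$ changes an even number of signs in the first orbit, and hence also in the second. So
\[ G \subseteq W(D_2) \times W(D_3). \]
The group $W(D_3)$ is the symmetric group $S_4$ on the four vectors $\pm e_3 \pm e_4 \pm e_5$ with an even number of minus signs. The image of $G$ in $S_4$ has order divisible by $3$. It fixes none of the four vectors, because $\{3, 4, 5\}$ is reversed. Hence it contains $A_4$.

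Let $G' \subseteq G$ be the subgroup generated by the elements of $3$-power order. It maps trivially to the $2$-group $W(D_2)$, and its image in $S_4$ is $A_4$, which acts transitively on $\{\pm e_3, \pm e_4, \pm e_5\}$. Choose $g_1 \in G$ with $g_1e_1 = -e_1$. Multiplying on the left by an element of $G'$, we obtain $g \in G$ with
\[ ge_1 = -e_1 \quad \text{and} \quad ge_3 = -e_3. \]
Every $g$-invariant vector has first and third coordinates $0$. So if $y$ lay in $D_5^* + (\Q^5)^{\langle g \rangle}$, then $D_5^*$ would contain a vector with first coordinate $\frac{1}{2}$ and third coordinate $0$. There is no such vector. By \eqref{eq:h1}, the class of $y$ is nonzero on $\langle g \rangle$.
\end{proof}

\section{Approximation} \label{section:approximation}

We now move the point of Proposition \ref{prop:split}. The quadratic field is kept fixed in \S\ref{subsection:fixedfield} and varied in \S\ref{subsection:changingfield}, where we prove Theorem \ref{thm:existence}. The two steps are combined in \S\ref{subsection:brauermanin} to prove Theorem \ref{thm:density}.

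\subsection{Approximation over a fixed field} \label{subsection:fixedfield}

Since $\Br \bar{X} = 0$ and $H^3(k, \mathbb{G}_m) = 0$, the Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation} \label{eq:brauer}
\Br k \longrightarrow \Br X \longrightarrow H^1(k, \Lambda) \longrightarrow 0,
\end{equation}
and likewise over every finite extension of $k$.

\begin{notation}
Fix a finite set $B \subseteq \Br X$ of representatives for the nonzero elements of $H^1(k, \Lambda)$. Fix a finite set $\Sigma_0$ of places, containing the archimedean ones, such that $X$ has a smooth proper model over the ring of $\Sigma_0$-integers to which all elements of $B$ extend. If $v \notin \Sigma_0$, then each $\beta \in B$ vanishes at every point of $X$ over a finite extension of $k_v$.
\end{notation}

We rely on the following result.

\begin{thm}[Salberger--Skorobogatov \cite{SS91}] \label{thm:ss}
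If $X'$ is a quartic del Pezzo surface over a number field $K$ and $X'(K) \neq \emptyset$, then $X'(K)$ is dense in $X'(\A_K)^{\Br}$.
\end{thm}

\begin{lem} \label{lem:fixedfield}
Let $K/k$ be a quadratic field extension with $K \not\subseteq L$ and $X(K) \neq \emptyset$. Let $\Sigma \supseteq \Sigma_0$ be a finite set of places, and let $P_v \in X(K \otimes_k k_v)$, $v \in \Sigma$, satisfy
\begin{equation} \label{eq:orthogonal}
\sum_{v \in \Sigma} \inv_v \cores_{K \otimes k_v/k_v} \beta(P_v) = 0 \quad \text{for all } \beta \in B.
\end{equation}
Then $(P_v)_{v \in \Sigma}$ lies in the closure of $X(K)$.
\end{lem}
\begin{proof}
The fields $K$ and $L$ are linearly disjoint, so restriction $H^1(k, \Lambda) \to H^1(K, \Lambda)$ is an isomorphism. By \eqref{eq:brauer}, the group $\Br X_K$ is generated by $\Br K$ and the restrictions of the elements of $B$. Complete $(P_v)_{v \in \Sigma}$ arbitrarily to an adelic point of $X_K$. The added components pair trivially with $B$, and corestriction preserves local invariants. So \eqref{eq:orthogonal} says that this adelic point lies in $X(\A_K)^{\Br}$. Now apply Theorem \ref{thm:ss}.
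\end{proof}

\subsection{Changing the field} \label{subsection:changingfield}

Let $\Delta \subseteq Z$ be the divisor of nonreduced subschemes. It is the projectivised tangent bundle of $X$. The universal subscheme $\pi \colon \Xi \to Z$ is the blowup of $X \times X$ along the diagonal. It is a double cover given locally by $u^2 = \delta$, where $\delta$ is an equation for $\Delta$.

A point $z \in Z$ spans a line in $\PP^4$. If this line is not contained in $X$, then the quadrics of the pencil restrict on it to the multiples of an equation for $z$. So the line lies on a unique member $Q_{t(z)}$. Let $Z^\circ \subseteq Z$ be the open subset where the line is not in $X$ and $Q_{t(z)}$ is smooth. We obtain a morphism
\[ t \colon Z^\circ \longrightarrow \PP^1. \]
Its fibre over $t_1$ is an open subset of the variety of lines on the smooth quadric threefold $Q_{t_1}$, which is a Severi--Brauer threefold. In particular, a fibre with a $k$-point is open in $\PP^3_k$ and satisfies weak approximation.

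\begin{proof}[Proof of Theorem \ref{thm:existence}]
We may enlarge $\Sigma$, prescribing further algebras $K_v$ as we please. So we may assume that $\Sigma \supseteq \Sigma_0$ and that some $K_v$ is a field. For $v \in \Sigma$, choose $x_v \in X(k_v)$ and $N_v \subseteq Z^\circ(k_v)$ as in Lemma \ref{lem:neighbourhood} below. By part (1) of that lemma, $N_v$ contains a subscheme $\{x_v', x_v''\}$ consisting of two distinct $k_v$-points.

Let $K_0$ be the field given by Proposition \ref{prop:split}. Since $K_0 \otimes_k k_v \cong k_v \times k_v$, we can regard $(x_v', x_v'')$ as a point $P_v \in X(K_0 \otimes_k k_v)$. We check \eqref{eq:orthogonal}. For $\beta \in B$, part (2) of Lemma \ref{lem:neighbourhood} gives
\[ \sum_{v \in \Sigma} \inv_v \cores \beta(P_v) = \sum_{v \in \Sigma} \inv_v (2\beta)(x_v). \]
By Lemma \ref{lem:lattice} (1) and \eqref{eq:brauer}, the class $2\beta$ comes from some $\alpha \in \Br k$. Evaluating at a point of $X(k_v)$ shows that $\inv_v \alpha = 0$ for $v \notin \Sigma_0$. So the sum above equals $\sum_v \inv_v \alpha = 0$.

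By Lemma \ref{lem:fixedfield}, there is a point of $X(K_0)$ close to all the $P_v$. Together with its conjugate, it defines a point $z_1 \in Z^\circ(k)$ lying in $N_v$ for every $v \in \Sigma$. Put $t_1 = t(z_1) \in \PP^1(k)$. By part (1) of Lemma \ref{lem:neighbourhood}, for each $v \in \Sigma$ there is a point $z_v \in N_v$ with $t(z_v) = t_1$ and $z_v \cong \Spec K_v$. The fibre $t^{-1}(t_1)$ contains $z_1$, so it satisfies weak approximation. Choose a $k$-point $z_2$ of this fibre close to all the $z_v$. Then $z_2 \cong \Spec K$ for a quadratic \'etale algebra $K$ with $K \otimes_k k_v \cong K_v$ for all $v \in \Sigma$. The algebra $K$ is a field because some $K_v$ is, and $X(K) \neq \emptyset$ because $z_2$ is a subscheme of $X$.
\end{proof}

\begin{lem} \label{lem:neighbourhood}
For every place $v$, there exist a point $x_v \in X(k_v)$ and a nonempty open set $N_v \subseteq Z^\circ(k_v)$ with the following properties.
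\begin{enumerate}[(1)]
\item For every $t_1 \in t(N_v)$ and every quadratic \'etale $k_v$-algebra $K_v$, there is a point $z \in N_v$ with $t(z) = t_1$ and $z \cong \Spec K_v$.
\item If $z \in N_v$ consists of two distinct $k_v$-points $x'$ and $x''$, then $\beta(x') = \beta(x'') = \beta(x_v)$ for all $\beta \in B$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $\Delta$ meets $Z^\circ$ and that $t$ is nonconstant on $\Delta \cap Z^\circ$. Let $q_1$ and $q_2$ be quadratic forms defining $X$, and let $x \in X(\bar{k})$ lie on no line of $\bar{X}$. The forms induce binary quadratic forms on $T_xX$. These have no common zero, since a common zero would give a line in $\bar{X}$ through $x$. The tangent line in the direction $\xi$ lies on the quadric $q_2(\xi)q_1 - q_1(\xi)q_2 = 0$. This quadric therefore varies with $\xi$, and is smooth for general $\xi$.

Since $X(k_v) \neq \emptyset$, the set $\Delta(k_v)$ is Zariski dense in $\Delta$. So we can choose $z_0 \in (\Delta \cap Z^\circ)(k_v)$ at which the differential of $t|_\Delta$ is nonzero. Let $x_v$ be the support of $z_0$, and write $\pi$ near $z_0$ as $u^2 = \delta$. Then $t$ and $\delta$ are part of a system of analytic coordinates at $z_0$. Let $N_v$ be a small box around $z_0$ in these coordinates.

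A point $z \in N_v$ is the spectrum of $k_v[u]/(u^2 - \delta(z))$. Every neighbourhood of $0$ in $k_v$ meets every class of $k_v^\times/k_v^{\times 2}$, so (1) holds. As $z$ tends to $z_0$, its $k_v$-points tend to $x_v$, because $\pi$ is proper. So (2) holds once $N_v$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degrees}]
In the proof of Theorem \ref{thm:existence}, the smooth quadric $Q_{t_1}$ contains a line over $k$. Its equation is therefore the sum of two hyperbolic planes and a form of rank $1$. Rescaling gives (1).

For (2), the existence of a point over a given field is a birational invariant of smooth projective varieties, by the Lang--Nishimura lemma. By \cite{Isk79}, we may therefore assume that the surface is a conic bundle over a conic, or a del Pezzo surface. In the first case the base has a rational point by the Hasse--Minkowski theorem, and the fibre over it has a point of degree at most $2$. Del Pezzo surfaces of degree at least $5$ satisfy the Hasse principle (see \cite[Chapter IV]{Man86} and \cite{SD72}). On a del Pezzo surface of degree $n \leq 3$, two general anticanonical curves meet in a scheme of length $n$. The case of degree $4$ is Theorem \ref{thm:existence}.
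\end{proof}

\subsection{The Brauer--Manin set} \label{subsection:brauermanin}

For $\beta \in B$, pull $\beta$ back along the projection $\Xi \to X$ and take its corestriction from $k(\Xi)$ to $k(Z)$. Residues commute with corestriction, so by purity this defines a class $\beta^{[2]} \in \Br Z$. The cover $\pi$ is \'etale away from $\Delta$. So at a reduced point $z \in Z(k_v)$, corresponding to $P \in X(K_v)$ for a quadratic \'etale algebra $K_v$, we have
\begin{equation} \label{eq:cores}
\beta^{[2]}(z) = \cores_{K_v/k_v}\beta(P).
\end{equation}
Reduced points are dense in $Z(k_v)$. It follows that $\beta^{[2]}$ vanishes on $Z(k_v)$ for $v \notin \Sigma_0$.

\begin{proof}[Proof of Theorem \ref{thm:density}]
Theorem \ref{thm:existence} shows that $Z(k) \neq \emptyset$. We prove that every adelic point $(z_v)$ of $Z$ that is orthogonal to the classes $\beta^{[2]}$, $\beta \in B$, lies in the closure of $Z(k)$. This implies (1). It also implies (2), since $B$ is empty in that case by Lemma \ref{lem:lattice} (2).

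Let $\Sigma \supseteq \Sigma_0$ be a finite set of places. After a small perturbation, which does not change the values of the $\beta^{[2]}$, we may assume that $z_v$ is reduced for all $v \in \Sigma$. Then $z_v$ corresponds to a point $P_v \in X(K_v)$ for a quadratic \'etale $k_v$-algebra $K_v$.

Choose a finite place $w \notin \Sigma$ that splits completely in $L$, and a quadratic field extension $K_w/k_w$. Theorem \ref{thm:existence}, applied to $\Sigma \cup \{w\}$, gives a quadratic field $K$ with $X(K) \neq \emptyset$ and with the prescribed completions. The condition at $w$ ensures that $K \not\subseteq L$. Fix isomorphisms $K \otimes_k k_v \cong K_v$ for $v \in \Sigma$. By \eqref{eq:cores} and the vanishing of $\beta^{[2]}$ outside $\Sigma_0$, the points $P_v$ satisfy \eqref{eq:orthogonal}. Lemma \ref{lem:fixedfield} now gives $P \in X(K)$ arbitrarily close to all the $P_v$. The subscheme formed by $P$ and its conjugate is a point of $Z(k)$ arbitrarily close to $z_v$ for all $v \in \Sigma$.
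\end{proof}

\end{document}
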